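# The Price of Adversarial Robustness in Turnstile Streams Is Polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on turnstile streams chosen by an adaptive adversary. First, every estimation problem with an $s$-bit linear sketch has a robust algorithm with the same accuracy and $\tilde O(s^3)$ bits. Second, for $p>2$ the moment $F_p$ has a robust $(1\pm\varepsilon)$-approximation in nearly optimal space, as does every symmetric norm of polynomial growth. Third, polynomial overhead is sometimes necessary: an explicit symmetric norm takes $\tilde O(n^{1/3})$ bits on oblivious streams and $\tilde\Theta(n^{1/2})$ bits on adaptive ones.

## 1. Introduction

A vector $x\in\mathbb Z^n$ starts at $0$ and receives $m\ge2$ updates $x\leftarrow x\pm e_i$. Polynomially bounded updates can be split into such unit updates. The algorithm outputs an estimate after each update. It is *robust* if, with probability at least $1-\delta$, all estimates are correct even when each update depends on the earlier outputs [BJWY]. Our upper bounds count stored random bits, and $\tilde O$ hides polylogarithmic factors.

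### Previous results

Linear sketches are not themselves robust [HW, G24]. On turnstile streams, the methods of [BJWY, HKMMS, BEO] use space polynomial in $m$. Gribelyuk, Lin, Woodruff, Yu and Zhou broke this barrier. To my knowledge, the state of the art is as follows.

- **Moments.** Robust $(1\pm\varepsilon)$-approximation in $\mathrm{poly}(1/\varepsilon,\log n)$ bits is known for $F_2$ [G26a] and for $F_p$ with $0\le p\le2$ [G26b]. For $F_2$, $\tilde O(\varepsilon^{-2})$ bits suffice [G26c]. For $p>2$ on long streams, only a $2^{O(C)}$-approximation in $\tilde O(n^{1-2/p+1/C})$ bits is known [G26a].
- **General transformations.** The "weak equivalence theorem" of [G26b] applies to norms. It turns an $s$-bit sketch with distortion $D$ into a robust algorithm with $\mathrm{poly}(s,\log n)$ bits and distortion $O(sD)$.
- **Separations.** Oblivious and robust space differ for a purpose-built problem modelled on adaptive data analysis [KMNS], and for search problems [CGS]. Whether they differ for a natural statistical estimation problem on turnstile streams is recorded as a well-known open problem in [G24].

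### New results

An *estimation problem* has possible outputs $v_0<\dots<v_J$, where $J\le\mathrm{poly}(nm)$, and for each $x$ a set of consecutive acceptable outputs. This covers multiplicative approximation, additive approximation and promise decision problems.

A *linear sketch of size $s\ge\log n$* consists of a uniform seed $\omega\in\{0,1\}^s$, a homomorphism $A_\omega$ from $\mathbb Z^n$ to an abelian group $G$ of order at most $2^s$, and a decoder $f_\omega:G\to\{0,\dots,J\}$. Enumerating $G$, group operations, and evaluating $A_\omega e_i$ and $f_\omega$ must take $O(s)$ space. The sketch solves the problem if, for each $x$ with $\|x\|_1\le m$, the output with index $f_\omega(A_\omega x)$ is acceptable with probability at least $2/3$.

**Theorem 1.** Every estimation problem solved by a linear sketch of size $s$ has a robust algorithm using $s^3\,\mathrm{polylog}(snm/\delta)$ bits.

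A norm $L$ is *symmetric* if it is invariant under permutations and sign changes. Such a norm is monotone in each $|x_i|$. Normalize $L(e_1)=1$ and put $\varphi(j)=L(e_1+\dots+e_j)$. Let $\mathrm{mmc}(L)$ be the largest ratio, over $d\le n$, between the maximum and the median of $L$ on the Euclidean unit sphere of $\mathbb R^d$. We assume oracle access to $L$ on vectors given as lists of values with multiplicities.

Błasiok et al. [BBCKY] give a linear sketch of size $\mathrm{mmc}(L)^2\,\mathrm{poly}(1/\varepsilon,\log(nm))$ that $(1\pm\varepsilon)$-approximates $L$. They also show that $\Omega(\mathrm{mmc}(L)^2)$ bits are necessary for small constant $\varepsilon$. Theorem 1 therefore makes every symmetric norm robust with about $\mathrm{mmc}(L)^6$ bits. Under a growth condition we get the optimal exponent.

**Theorem 2.** Fix constants $q\ge1$ and $0<c\le1$. Suppose that the symmetric norm $L$ satisfies
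$$\varphi(j')\ge c\,(j'/j)^{1/q}\,\varphi(j)\qquad(1\le j\le j'\le n).\tag{1}$$
Then $L$ has a polynomial-time robust $(1\pm\varepsilon)$-approximation using $\mathrm{mmc}(L)^2\,\mathrm{poly}(1/\varepsilon,\log(nm/\delta))$ bits. In particular, for every constant $p>2$, $F_p$ has one using $n^{1-2/p}\,\mathrm{poly}(1/\varepsilon,\log(nm/\delta))$ bits.

Let $\mathrm{top}_k(x)$ be the sum of the $k$ largest values $|x_i|$.

**Theorem 3.** Let $n=k^6$ and $L_k(x)=\mathrm{top}_k(x)+k^{-2}\|x\|_1$. Consider $(1\pm0.1)$-approximation of $L_k$ on streams of length $Ck^7$, for a large constant $C$, with success probability $2/3$.

1. On oblivious streams, a linear sketch of size $\tilde O(k^2)$ suffices.
2. Every robust algorithm needs $\Omega(k^3)$ bits, even if it has free access to a random string and all frequencies stay in $\{0,1,2\}$.
3. A robust algorithm with $\tilde O(k^3)$ bits exists.

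This answers the separation question with an explicit norm. It also shows that the exponent in Theorem 1 cannot be below $3/2$, and that condition (1) cannot be dropped from Theorem 2.

### Ideas and credit

Theorem 2 uses level sets, as in the work of Braverman, Manning, Wu and Zhou [BMWZ] on private norm estimation. They privately release level-set statistics once, then answer any number of norm queries by post-processing. They do not consider adaptive streams.

We make a similar release that survives future updates. Level-set statistics of a sketch are released privately into a public model of the sketch's state, defined for every seed. By linearity, the model can be advanced through the stream using fresh seeds. The secret seeds are exposed only when the model needs a correction.

Corrections use private multiplicative weights [HR], and privacy protects the seeds as in [HKMMS]. The recursion follows the estimator–corrector–learner tree of [G26a]. The new ingredient is to learn *a distribution over sketch states for each seed*. This class of models is closed under updates and needs no geometry, so errors only add across levels.

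The lower bound combines interactive fingerprinting [SU], which also underlies [KMNS], with an information bound in the style of the needle problem [LZ, BGL+].

## 2. A private tester

A *test* is a function $g$ from seeds to $[-1,1]$. We write $\mathbb Eg$ for its mean over a uniform seed. The next lemma is a variant of the reusable holdout [DFH+]. The posterior argument in its proof is in the style of [RRST] and also appears in [G26c].

**Lemma 4.** Let $0<\theta_0\le\min(1,W_0)$, $\Lambda\ge4$ and $\delta\le1/2$. There is a tester that stores
$$r=O\big(\sqrt\Lambda\,W_0\,\theta_0^{-2}\log^2(Q/\theta_0\delta)\big)$$
independent seeds, answers each test with *hit* or *miss*, and has the following guarantee. Suppose an adaptive analyst sees only the answers, and stops after at most $Q$ tests and at most $\Lambda$ hits. Then with probability at least $1-\delta$, every submitted test with $\mathbb E|g|\le W_0$ satisfies
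$$\text{hit}\Rightarrow\mathbb Eg\ge\theta_0,\qquad\text{miss}\Rightarrow\mathbb Eg\le3\theta_0.$$

*Proof.* We may assume that the analyst is deterministic. Put
$$\eta=\frac{\theta_0}{20W_0},\quad\delta_0=\frac{\theta_0\delta}{240},\quad\lambda=\frac{\ln(e/\delta_0)}{\eta},\quad\kappa=\frac1{3\lambda\sqrt\Lambda},\quad r=\Big\lceil\frac{8\ln(12Q/\delta)}{\kappa\theta_0}\Big\rceil.$$
Bars denote averages over the stored seeds $\omega_1,\dots,\omega_r$. The tester answers *hit* at random, with log-odds $\kappa r(\bar g-2\theta_0)/2$. Except with probability $\delta/3$, every hit has $\bar g\ge1.5\theta_0$ and every miss has $\bar g\le2.5\theta_0$. It remains to show that $|\bar g-\mathbb Eg|\le\theta_0/2$.

*Privacy.* Let $P,P'$ be the laws of the transcript $\mathcal T$ for two samples that differ in one seed. Given the history, let $\phi$ be the next hit probability under $P$. The log-odds under $P'$ are larger by some $u\in[-\kappa,\kappa]$.

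Put $\psi(v)=1+\phi(e^v-1)$. The answer $a\in\{0,1\}$, where $1$ means hit, has likelihood ratio $R=\psi(u)e^{-ua}$. For $|v|\le1$ we have $\psi(v)\le e^{\phi(v+v^2)}$, so
$$\mathbb E_P[R^\lambda e^{-a/\Lambda}]=\psi(u)^\lambda\,\psi(-\lambda u-1/\Lambda)\le\exp\big(\phi\,(3\lambda^2\kappa^2+2\Lambda^{-2}-\Lambda^{-1})\big)\le1.$$
There are at most $\Lambda$ hits, so $\mathbb E_P(P/P')^\lambda\le e$. Markov's inequality gives $P[P/P'>e^\eta]\le\delta_0$, and hence
$$\sum_{\mathcal T}\big(P(\mathcal T)-e^\eta P'(\mathcal T)\big)_+\le\delta_0.\tag{2}$$

*Posteriors.* Fix $\omega_1,\dots,\omega_{j-1}$. Let $P_\omega$ be the law of $\mathcal T$ given $\omega_j=\omega$, and let $P_*=\mathbb E_\omega P_\omega$. By convexity, (2) holds for the pair $P_\omega,P_*$ in both orders.

Given $\mathcal T$, the seed $\omega_j$ has density $P_\omega(\mathcal T)/P_*(\mathcal T)$ with respect to the uniform distribution. Let $\chi_j$ be the mean, over uniform $\omega$, of the distance from this density to $[e^{-\eta},e^\eta]$. By (2), $\mathbb E\chi_j\le2\delta_0$. So $\bar\chi\le\theta_0/40$ except with probability $\delta/3$.

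*Concentration.* Condition on $\mathcal T$, which fixes all tests. Let $h$ be the positive or negative part of a test, and put $p_j=\mathbb E[h(\omega_j)\mid\mathcal T,\omega_{<j}]$. Then
$$|p_j-\mathbb Eh|\le(e^\eta-1)\mathbb Eh+\chi_j.$$
For either sign, $\exp\sum_j\big(\pm\eta(h(\omega_j)-p_j)-\eta^2p_j\big)$ has mean at most $1$. Hence, except with probability $\delta/3$, all of the at most $2Q$ functions $h$ satisfy
$$|\bar h-\bar p|\le\eta\bar p+\frac{\ln(12Q/\delta)}{\eta r}\le\eta\bar p+\frac{\theta_0}8.$$
Together these give $|\bar h-\mathbb Eh|\le3\eta\,\mathbb Eh+2\bar\chi+\theta_0/8$. Adding the two parts of $g$ gives $|\bar g-\mathbb Eg|\le3\eta W_0+4\bar\chi+\theta_0/4\le\theta_0/2$. ∎

## 3. Tracking the level sets of any sketch

Fix a linear sketch of size $s$ and a translation-invariant metric on $G$, computable in $O(s)$ space. Let $\gamma\ge0$ satisfy
$$\mathrm{dist}(y,y')\le2\gamma\ \Longrightarrow\ |f_\omega(y)-f_\omega(y')|\le2\gamma.\tag{3}$$
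Let $0<\theta\le W\le1$. Call $x$ *quiet* if $\Pr_\omega[\mathrm{dist}(A_\omega x,0)>\gamma]\le W$. When $\gamma=0$ and $W=1$, condition (3) is automatic and every vector is quiet.

The adversary streams updates and requests at most $m$ reports, which we call *rounds*. Let $x^t$ be the vector in round $t$, with $x^0=0$. Put
$$F_t(u)=\Pr_\omega[f_\omega(A_\omega x^t)>u],\qquad H=\lceil\log_2m\rceil.$$

**Proposition 5.** There is an algorithm using $s^3\theta^{-1}(W/\theta)^5\,\mathrm{polylog}(smJ/\theta\delta)$ bits with the following guarantee against any adaptive adversary. With probability at least $1-\delta$, in every round $t$ such that $x^1,\dots,x^t$ are quiet, it reports a function $\hat F_t$ with
$$F_t(u+2H\gamma)-\theta\le\hat F_t(u)\le F_t(u-2H\gamma)+\theta\qquad\text{for all real }u.$$

### The algorithm

Set
$$\theta_0=\frac\theta{4H},\quad W_0=15HW,\quad\alpha=\frac{\theta_0}{2W_0},\quad K=\Big\lceil8\Big(\frac{W_0}{\theta_0}\Big)^2\ln\frac{2^{s+1}}W\Big\rceil.$$
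We keep a chain of nodes at depths $0,\dots,H$. For *every* seed $\omega$, a node born in round $t_0$ has:

- an *anchor* $o_\omega=A_\omega(x-x^{t_0})$, where $x$ is the current vector;
- a *belief* $\mu_\omega$, which is a probability distribution on $G$.

An update $\pm e_i$ translates both by $\pm A_\omega e_i$. These objects are represented implicitly, as explained in Step 5 below. Each node also draws its own tester at birth.

The root is born in round $0$ with the point mass at $0$ as its belief. It is never corrected or replaced, so its belief is always the point mass at $A_\omega x$. Every other node is born with the belief $\pi$ that puts mass $1-W/2$ at $0$ and spreads mass $W/2$ uniformly over $G$.

The *target* $\nu_\omega$ of a non-root node is its parent's belief, with all mass within distance $2\gamma$ of the node's own anchor moved to that anchor. We write $\mu(D)$ for the mean of a function $D$ under $\mu$.

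In round $t$, do the following for $i=1,\dots,H$ in order.

1. Replace the node at depth $i$ by a newborn if $2^{H-i}$ divides $t-1$, or if its parent was born or corrected in this round.
2. Go through the following list of functions $D_\omega$ on $G$: first $\mathbf 1_{\{o_\omega\}}$, then $\pm\mathbf 1[f_\omega>u]$ for $u=0,\dots,J-1$. For each, submit to the *parent's* tester the test
$$g(\omega)=\nu_\omega(D_\omega)-\mu_\omega(D_\omega).$$
3. On a hit, *correct* the node: for every $\omega$, multiply $\mu_\omega(y)$ by $e^{\alpha D_\omega(y)}$ and normalize. Then restart the list. The node is *settled* once the whole list gives misses.

Abort if any node is hit $K+1$ times. Otherwise report $\hat F_t(u)=\mathbb E_\omega\,\mu_\omega(f_\omega>u)$, using the belief at depth $H$.

### Proof of Proposition 5

**Step 1: the testers are valid.** A node lives within one dyadic block of rounds. It gets a new child only in its first round, at the midpoint of that block, or in a round in which it is corrected. So it has at most $K+2$ children. Its tester therefore sees at most $\Lambda=K(K+2)+1$ hits and at most $Q=(m+\Lambda)(2J+1)$ tests.

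All beliefs, tests and reports are determined by the stream and the hit/miss answers. Thus, for any one tester, the adversary and the rest of the algorithm together form an analyst as in Lemma 4. There are at most $mH+1$ testers, indexed by birth round and depth. Give each failure probability $\delta/(2mH+2)$, and assume from now on that none fails. Assume also that the vectors in all rounds so far are quiet.

**Step 2: little mass lies off the anchor.** For a node at depth $i$, let
$$w=\mathbb E_\omega\,\mu_\omega(G\setminus\{o_\omega\}),\qquad w'=\mathbb E_\omega\,\nu_\omega(G\setminus\{o_\omega\}).$$
Updates change neither quantity. We show by induction that $w\le10iW$ always, and that $w\le5iW$ when the node is settled. The root has $w=0$.

The anchors of a node and its parent differ by $A_\omega(x^a-x^b)$, where $a,b$ are their birth rounds. By quietness, they are more than $2\gamma$ apart with probability at most $2W$. The parent is settled, so $w'\le5(i-1)W+2W$.

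For a listed function $D_\omega$, put $D'_\omega=D_\omega-D_\omega(o_\omega)$. Using $D'_\omega$ changes neither the test nor the correction. Also $|D'_\omega|\le1$ and $D'_\omega(o_\omega)=0$. So while $w\le10iW$ we have
$$\mathbb E|g|\le w+w'\le W_0,\qquad\mathbb E_\omega\,\mu_\omega\big((D'_\omega)^2\big)\le W_0,\tag{4}$$
and the guarantee of Lemma 4 applies to the test.

At birth, $w\le W$. A hit on the first listed function decreases $w$. A miss on it gives $w\le w'+3\theta_0\le5iW$. Any other hit follows such a miss, and multiplies $w$ by at most $e^\alpha<2$. This completes the induction.

**Step 3: the algorithm does not abort.** Consider the potential $\Phi=\mathbb E_\omega\mathrm{KL}(\nu_\omega\|\mu_\omega)\ge0$ of a node. At birth,
$$\Phi\le\mathbb E_\omega\sum_y\nu_\omega(y)\ln\frac1{\pi(y)}\le W+w'\ln\frac{2^{s+1}}W\le2W_0\ln\frac{2^{s+1}}W.$$
A correction of the parent ends the node's life. So while the node lives, its target changes only by the translations that also move its belief, and these preserve $\Phi$.

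By (4) and $e^v\le1+v+v^2$ for $|v|\le1$, a correction decreases $\Phi$ by
$$\mathbb E_\omega\big[\alpha\,\nu_\omega(D'_\omega)-\ln\mu_\omega(e^{\alpha D'_\omega})\big]\ge\alpha\,\mathbb Eg-\alpha^2W_0\ge\frac{\theta_0^2}{4W_0}.$$
Hence the node is hit at most $K$ times.

**Step 4: accuracy.** At a settled node, $\mathbb E_\omega\mu_\omega(f_\omega>u)$ and $\mathbb E_\omega\nu_\omega(f_\omega>u)$ differ by at most $3\theta_0$, for every $u$. By (3), passing from the parent's belief to the target moves the value of $f_\omega$ by at most $2\gamma$. At the root, the tail function is exactly $F_t$. Summing over $H$ levels gives the claim with additive error $3\theta/4$. This leaves $\theta/4$ for rounding the report.

**Step 5: space.** Each node stores the names of the at most $K$ functions on which it was hit. Suppose these are $D^1,D^2,\dots$, and its anchors at those moments were $o^1,o^2,\dots$. Then
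$$\mu_\omega(y)\ \propto\ \pi(y-o_\omega)\exp\Big(\alpha\sum_jD^j_\omega(y-o_\omega+o^j_\omega)\Big).\tag{5}$$
For each seed in its own tester, a node maintains its current anchor. This needs only the updates made since its birth. It saves a copy of the anchor at each of its own corrections, at the birth of its current child, and at each correction of that child.

The child's anchors are differences of these values. So (5) gives both the node's belief and its child's belief on each stored seed, and a test can be evaluated there by enumerating $G$. Working with $O(s+K)$ plus polylogarithmically many bits of precision, we can simulate all the testers' coin tosses to within total variation distance $\delta/2$.

The node at depth $H$ was born in the current round, so all its anchors are $0$. Its report can be computed from its list of hits by enumerating seeds and $G$. If $f_\omega$ does not depend on $\omega$, no enumeration of seeds is needed.

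The total space is $\tilde O(rKs)$, where $K=\tilde O(s(W/\theta)^2)$ and $r=\tilde O(KW/\theta^2)$. This is the stated bound. ∎

### Proof of Theorem 1

Apply Proposition 5 with the discrete metric, $\gamma=0$, $W=1$ and $\theta=1/10$, requesting a report after every update. Output $v_u$ for the least integer $u\ge0$ with $\hat F_t(u)\le1/2$.

Suppose the acceptable indices are $u_1,\dots,u_2$. Then $F_t(u_2)\le1/3$, and $F_t(u)\ge2/3$ for all $u<u_1$. So the chosen index lies in $[u_1,u_2]$. ∎

## 4. Symmetric norms: proof of Theorem 2

We use the level-set approach of [IW, BBCKY, BMWZ], with one change: each level size is read from the tail probability of a *single* subsampled counter. That counter is usually near zero. Proposition 5 then applies with both $s$ and $W/\theta$ small.

Let $M=\mathrm{mmc}(L)$ and $\ell=\log_2(nm/\varepsilon\delta)$, and assume $\varepsilon\le1/200$. Since $\|x\|_\infty\le L(x)\le\|x\|_1$, we have $M\le n$.

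With probability above $1/2$, every coordinate of a random unit vector in $\mathbb R^{j'}$ is $O(\sqrt{\ell/j'})$ in absolute value. So the median of $L$ on that sphere is $O(\varphi(j')\sqrt{\ell/j'})$. The maximum is at least $\varphi(j)/\sqrt j$ for every $j\le j'$. Hence
$$\varphi(j)^2/\varphi(j')^2\le O(M^2\ell)\cdot j/j'\qquad(j\le j').\tag{6}$$
For $\ell_p$ with $p>2$, condition (1) holds with $q=p$, and (6) holds directly with $M=n^{1/2-1/p}$.

### Parameters

Let $h^*=O(\ell/\varepsilon)$ be the least integer with $(1+\varepsilon)^{1-h^*}\le\varepsilon/n$. Put
$$d=2\lceil C_1\ell\rceil,\quad\beta=\frac\varepsilon{12dH},\quad\Delta=\frac2{(c\beta)^q},\quad\zeta=\frac1{12}\Big(\frac{c\varepsilon}{h^*+1}\Big)^q,$$
$$B=\frac{C_2M^2\ell^2}{\beta^2}+\frac{\Delta^2}\zeta,\qquad\theta=\frac\zeta B,\qquad W=\frac{2\Delta}B.$$
Here $C_2$ is a large absolute constant, and $C_1=C_1(c,q)$ is large enough that $e2^{-d}\le\theta$. Note that
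$$1/\theta=M^2\,\mathrm{poly}(\ell/\varepsilon),\qquad W/\theta=\mathrm{poly}(\ell/\varepsilon),\qquad(\Delta/B)^2\le\theta.$$

### One level

Fix a scale $V$ and a threshold $0<\tau\le V$. Let $j\ge1$ be the largest index at most $n$ with $\tau\varphi(j)\le V$. Let $\rho$ be the power of two in $(1/(2Bj),\,1/(Bj)]$.

Take $d$-wise independent variables $\xi_i\in\{0,\pm1\}$, each equal to $1$ with probability $\rho/2$ and to $-1$ with probability $\rho/2$. Put
$$Y=\sum_i\xi_ix_i,\qquad\gamma=2d\beta\tau=\frac{\varepsilon\tau}{6H},\qquad N_x(u)=|\{i:|x_i|>u\}|.$$

**Lemma 6.** If $L(x)\le V$, then $\Pr[|Y|>\gamma]\le W$. Moreover, for all $u\ge\gamma$,
$$\rho N_x(u+\gamma)-2\theta\le\Pr[|Y|>u]\le\rho N_x(u-\gamma)+2\theta.$$

*Proof.* Call coordinate $i$ *big* if $|x_i|>\beta\tau$, and *small* otherwise. If there are $j'>j$ big coordinates, then
$$\beta\tau\varphi(j')\le V<\tau\varphi(j+1),$$
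and (1) gives $j'\le(j+1)(c\beta)^{-q}$. So there are always at most $\Delta j$ big coordinates.

Let $x^*$ be the decreasing rearrangement of $|x|$. For $i>j$ we have $x_i^*\le V/\varphi(i)<\tau\varphi(j+1)/\varphi(i)$. By (6), the squares of the small coordinates sum to at most
$$j\tau^2+\sum_{i>j}O(M^2\ell)\,\tau^2j/i=O(M^2\ell^2j\tau^2).$$

Let $\beta\tau X$ be the contribution of the small coordinates to $Y$. Then $X$ is a sum of symmetric variables bounded by $1$, and the choice of $B$ makes their total variance at most $1$. Under full independence $\mathbb E\cosh X\le e$, so $\mathbb EX^d\le e\,d^d$. This moment is the same under $d$-wise independence. Thus the small coordinates contribute more than $\gamma$ in absolute value with probability at most $e2^{-d}\le\theta$.

Call $i$ *sampled* if $\xi_i\ne0$. Some big coordinate is sampled with probability at most $\rho\Delta j\le\Delta/B$. This gives the first claim.

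Now suppose that the small contribution is at most $\gamma$ in absolute value. If $|Y|>u$, then either a coordinate above $u-\gamma$ is sampled, or two big coordinates are. The latter event has probability at most $(\Delta/B)^2\le\theta$. This gives the upper bound.

Conversely, $|Y|>u$ if exactly one big coordinate is sampled and it is above $u+\gamma$. By pairwise independence, that event has probability at least $\rho N_x(u+\gamma)-(\Delta/B)^2$. This gives the lower bound. ∎

View $Y$ as a linear sketch into $G=\mathbb Z_{2m+1}$ with the cyclic metric, and let $f(y)=\mathrm{dist}(y,0)$. Since $\|x\|_1\le m$, we have $f(Y)=|Y|$. Condition (3) holds, and $s=\mathrm{poly}(\ell)$. By Lemma 6, every $x$ with $L(x)\le V$ is quiet.

Proposition 5 therefore applies with $M^2\,\mathrm{poly}(\ell/\varepsilon)$ bits. It runs in polynomial time, because $|G|=2m+1$ and $f$ does not depend on the seed. Since $(2H+1)\gamma\le\varepsilon\tau/2$, the number $\hat F_t(\tau)/\rho$ is within $3\theta/\rho\le6\zeta j$ of the interval
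$$\big[N_x((1+\varepsilon)\tau),\ N_x(\tau/(1+\varepsilon))\big].$$

### Reconstructing the norm

Run this procedure for each threshold $\tau_h=V(1+\varepsilon)^{-h}$ with $0\le h\le h^*$. Write $j_h$ for the corresponding index $j$, and round each estimate to the nearest integer $\hat N_h$. Then
$$N_x(\tau_{h-1})-E_h\le\hat N_h\le N_x(\tau_{h+1})+E_h,\qquad E_h=\lfloor12\zeta j_h\rfloor.$$
With $\varphi(0)=0$, condition (1) gives $\tau_h\varphi(E_h)\le(12\zeta)^{1/q}V/c$. Hence $\sum_h\tau_h\varphi(E_h)\le\varepsilon V$.

For $i\in[n]$, let $\hat x_i=\max\{\tau_h:\hat N_h\ge i\}$, or $0$ if there is no such $h$.

If $\hat x_i=\tau_h$, then $x_i^*>\tau_{h+1}$, with at most $E_h$ exceptions for each $h$. So
$$L(\hat x)\le(1+\varepsilon)L(x)+\varepsilon V.$$
If $x_i^*\in(\tau_{h-1},\tau_{h-2}]$ with $2\le h\le h^*$, then $\hat x_i\ge\tau_h$, again with at most $E_h$ exceptions. All remaining coordinates are at most $\varepsilon V/n$. So
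$$L(x)\le(1+\varepsilon)^2\big(L(\hat x)+\varepsilon V\big)+\varepsilon V.$$
Therefore $|L(\hat x)-L(x)|\le4\varepsilon V$ whenever $L(x)\le V$.

### Choosing the scale

Run one copy for each power of two $V\in[1,14m]$, and split the failure probability among all copies and thresholds. Every copy receives every update. After an update, request a report only from the copy with the least $V\ge2\hat L+1$, where $\hat L$ is the previous output (initially $0$).

Suppose inductively that $\hat L$ had relative error at most $1/2$. An update changes $L$ by at most $1$, so the new vector satisfies
$$L(x)\le V\le6L(x)+8\le14\max(1,L(x)).$$
Thus reports are requested only on quiet vectors, and the error is at most $56\varepsilon\max(1,L(x))$.

Nonzero integer vectors have $L(x)\ge1$. Output $0$ if $L(\hat x)<1/2$, and $L(\hat x)$ otherwise. The relative error is at most $56\varepsilon\le1/2$, which continues the induction. Rescaling $\varepsilon$ proves Theorem 2. ∎

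## 5. The separation: proof of Theorem 3

### The upper bounds

On the unit sphere of $\mathbb R^d$, we have $L_k\le\sqrt{\min(d,k)}+\sqrt d/k^2$. The median of $\|x\|_1$ is $\Omega(\sqrt d)$, and $\mathrm{top}_k(x)\ge\min(1,k/d)\|x\|_1$. So the median of $L_k$ is
$$\Omega\big(\min(d,k)/\sqrt d+\sqrt d/k^2\big).$$
For $d\le k$ the ratio of maximum to median is $O(1)$. For $d>k$ it is $O(k)$, because $k/\sqrt d+\sqrt d/k^2\ge2/\sqrt k$. Hence $\mathrm{mmc}(L_k)=O(k)$. Part 1 follows from [BBCKY], taking a median of $O(\log m)$ copies.

For part 3, track $\|x\|_1$ robustly within $1\pm0.01$ [G26b]. For each power of two $V$, number the times at which this estimate lies in $[V,2V)$, counting the start of the stream as time $0$. For each dyadic interval of these times, record the change in $x$ with a fresh Count-Median sketch of width $O(k^3\log m)$. With width $w$ and logarithmically many rows, this sketch recovers all coordinates of a vector $y$ to within $O(\|y\|_1/w)$ with high probability [CM].

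Each change has $\ell_1$-norm $O(V)$. It is independent of its sketch, because the sketch is not read until the interval ends. The current vector is a sum of $O(\log m)$ completed changes, and only the running and latest completed sketches of each length need to be kept. So we know every coordinate to within $V/(100k^3)$, and $\mathrm{top}_k(x)$ to within $V/(100k^2)$. This proves part 3.

### The adversary

Suppose a robust algorithm uses $S\le c_0k^3$ bits, where $c_0$ is a small constant and $k$ is large. We describe one randomized adversary. By averaging, we may fix the algorithm's random string so that it still succeeds against this adversary with probability at least $2/3$. Put
$$N=k^3,\quad T=10^{10}k^4,\quad p_-=\frac1{8k^2},\quad p_+=\frac8{k^2},\quad\Gamma=100\sqrt{Tp_+}.$$

Identify $[n]$ with $[N]\times[N]$. Each *block* $b\in[N]$ gets a uniform *key* $X_{0,b}\in[N]$, and is secretly declared *real* or *dummy* by a fair coin. The adversary first inserts all items $(b,X_{0,b})$. Every block has a score, initially $0$. A block is *live* if it is real and has not yet been flagged.

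Round $t=1,\dots,T$ proceeds as follows.

1. Choose $p_t=p_-$ with probability $2/5$, and $p_t=p_+$ with probability $2/5$. Otherwise the round is a *probe*, and $p_t$ has density $1/(Zp(1-p))$ on $(p_-,p_+)$. The normalizing constant satisfies $Z\le5$.
2. For each $b$, independently draw $c_{t,b}\sim\mathrm{Bernoulli}(p_t)$ and a uniform $X_{t,b}\in[N]$. The *guess* of $b$ is its key if $b$ is live and $c_{t,b}=1$. Otherwise it is $X_{t,b}$.
3. Insert $(b,\text{guess of }b)$ for every $b$. Let $a_t=1$ if the algorithm's estimate is now at least $3.6k$, and $a_t=0$ otherwise. Then delete these $N$ items.
4. In a probe round, add $a_t(c_{t,b}-p_t)$ to the score of each block $b$. Permanently *flag* any block whose score is at least $\Gamma$.

The stream has length $O(k^7)$, and all frequencies lie in $\{0,1,2\}$. If exactly $w$ guesses equal their keys, then $L_k=3k+\min(w,k)$ when $a_t$ is read. So a correct estimate gives
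$$w\le k/4\ \Rightarrow\ a_t=0,\qquad w\ge k\ \Rightarrow\ a_t=1.\tag{7}$$

### Small memory means few flags

We need a sequential form of the Hellinger inequality used for multiparty disjointness [Jay]. Information is measured in nats.

**Lemma 7.** Let $P,P'$ be laws of a finite sequence of discrete variables. Suppose that, given the past, step $j$ under $P'$ has density $\lambda_j$ with respect to step $j$ under $P$. Put $\epsilon=\sum_j\mathbb E_P(\sqrt{\lambda_j}-1)^2$. Then $\mathrm{TV}(P,P')\le7\sqrt\epsilon$.

*Proof.* Let $d_j=\sqrt{\lambda_j}-1$. Given the past, $\mathbb E\lambda_j=1$, so $\mathbb Ed_j=-\frac12\mathbb Ed_j^2$. Splitting $\sum d_j$ into a martingale and its drift gives $\mathbb E|\sum d_j|\le\sqrt\epsilon+\epsilon/2$.

If $\sum d_j^2\le1/4$, then $\ln(1+d_j)\ge d_j-d_j^2$ for all $j$, and so
$$1-\prod\lambda_j\le-\sum\ln\lambda_j\le2\Big|\sum d_j\Big|+2\sum d_j^2.$$
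Otherwise $1-\prod\lambda_j\le4\sum d_j^2$. Therefore $\mathrm{TV}=\mathbb E_P(1-\prod\lambda_j)_+\le2\sqrt\epsilon+5\epsilon$. Since also $\mathrm{TV}\le1$, the lemma follows. ∎

**Lemma 8.** The expected number of real blocks that are ever flagged is at most $N/1000$.

*Proof.* The coins $c_{t,b}$ of a dummy block never affect the stream. Given everything else, its score is a sum of independent centered variables with total variance at most $Tp_+$. By Kolmogorov's inequality, it is flagged with probability at most $10^{-4}$. We show that, on average, making a block real changes this probability very little.

*Setup.* Condition on the data $\mathcal Y$ consisting of all $p_t$, all $c_{t,b}$, the real/dummy labels, and the keys of the real blocks. Let $\Sigma_t$ be the algorithm's memory after round $t$, together with $a_1,\dots,a_t$. Let $\Sigma_0$ be its memory after the keys are inserted, and let $\Sigma_{-1}$ be empty.

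The scores are determined by $\mathcal Y$ and the answers. Hence $\Sigma_t$ is a function of $\Sigma_{t-1}$ and the independent vector $X_t=(X_{t,b})_b$. For a dummy block $b$ and $0\le t\le u\le T$, put
$$I_b(t,u)=I(X_{t,b};\Sigma_u\mid\Sigma_{t-1}),\qquad I(t,u)=\sum_{b\text{ dummy}}I_b(t,u).$$

*One block.* Fix a dummy block $b$. Let $t_1<\dots<t_h$ be the rounds with $c_{t,b}=1$, and put $t_0=0$ and $t_{h+1}=T+1$. Let $P$ be the law of the Markov chain $(\Sigma_{t_{j+1}-1})_{j=0}^h$. Let $P_z$ be its law conditioned on $X_{t_j,b}=z$ for all $j=0,\dots,h$.

Up to the moment $b$ is flagged, the experiment behind $P_z$ is exactly the one in which $b$ is real with key $z$. Whether $b$ is ever flagged is determined by the last state $\Sigma_T$.

Each transition kernel of $P$ is the average over uniform $z$ of the corresponding kernel of $P_z$. We have $\sum(\sqrt\mu-\sqrt\nu)^2\le\mathrm{KL}(\mu\|\nu)$ for any distributions $\mu,\nu$. So the quantity $\epsilon$ of Lemma 7 for $(P,P_z)$, averaged over $z$, is at most
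$$\epsilon_b:=\sum_{j=0}^hI_b(t_j,\,t_{j+1}-1).$$
Applying Lemma 7 and Jensen's inequality, and then averaging over $\mathcal Y$, gives
$$\Pr[b\text{ flagged}\mid b\text{ real}]\le10^{-4}+7\,\mathbb E[\sqrt{\epsilon_b}\mid b\text{ dummy}].\tag{8}$$

*All blocks.* By data processing, $I_b(0,u)\le I(X_{0,b};\Sigma_0)$. The keys are independent, so the terms with $j=0$ contribute at most $S$ to $\sum_{b\text{ dummy}}\epsilon_b$.

For $t\ge1$, independence of the coordinates of $X_t$ and the Markov property give
$$I(t,u)\le I(X_t;\Sigma_u\mid\Sigma_{t-1})=I(X_t;\Sigma_u\mid X_0,\dots,X_{t-1}).$$
Given $X_0,\dots,X_{t'-1}$, the undetermined part of $\Sigma_u$ consists of $S$ memory bits and $u-t'+1$ answers. The chain rule therefore yields
$$\sum_{t=t'}^uI(t,u)\le S+u-t'+1\qquad(1\le t'\le u).$$
Take $t'=\max(1,u-v)$ and average over $v\ge0$ with weights $p_-(1-p_-)^v$. This gives
$$\sum_{t=1}^u(1-p_-)^{u-t}I(t,u)\le S+1/p_-.\tag{9}$$

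The numbers $I_b(t,u)$ do not depend on the coins of dummy blocks, so we can now average over those coins. For $1\le t\le u<T$, the pair $(t,u)$ occurs in $\epsilon_b$ with probability at most $p_+^2(1-p_-)^{u-t}$. For $u=T$, the probability is at most $p_+(1-p_-)^{T-t}$. By (9), and since $Tp_+^2=O(1)$,
$$\mathbb E\sum_{b\text{ dummy}}\epsilon_b\le S+(Tp_+^2+p_+)(S+1/p_-)=O(S+k^2).$$

Each block is real or dummy with equal probability. By (8) and Cauchy–Schwarz, the expected number of flagged real blocks is at most
$$10^{-4}N+O\big(\sqrt{N(S+k^2)}\big).$$
This is at most $N/1000$ when $c_0$ is small and $k$ is large. ∎

### Accuracy forces too much score

With probability $1-o(1)$, at least $0.45N$ blocks are real. By Lemma 8, more than $0.2N$ of them are flagged with probability at most $0.005$. So at the start of any given round, at least $N/4$ blocks are live with probability at least $0.995-o(1)$. This event is independent of $p_t$.

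On this event, if $p_t=p_+$, then the number $w$ of correct guesses has mean at least $2k$. If $p_t=p_-$, then $w$ always has mean at most $k/8+1$. Given the past and $p_t$, $w$ is a sum of independent indicators. So in these two cases $w\ge k$ and $w\le k/4$ respectively, except with probability $o(1)$.

Let $g_t(p)=\mathbb E[a_t\mid p_t=p]$, which is a polynomial in $p$. The algorithm errs in round $t$ with probability at most $1/3$. By (7),
$$\tfrac25\big(g_t(p_-)+1-g_t(p_+)-0.005-o(1)\big)\le\tfrac13.$$
Hence $g_t(p_+)-g_t(p_-)\ge0.15$.

Given the past, $a_t$ depends on $p_t$ only through the coins of the live blocks. Differentiating their product law gives the fingerprinting identity
$$\mathbb E\Big[a_t\sum_{b\text{ live}}(c_{t,b}-p)\ \Big|\ p_t=p\Big]=p(1-p)\,g_t'(p).$$
So in each round, the expected total score added to live blocks is
$$\frac1{5Z}\int_{p_-}^{p_+}g_t'(p)\,dp\ge0.006.$$

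On the other hand, a block accumulates score at most $\Gamma+1$ while it is live. Therefore $0.006\,T\le N(\Gamma+1)$. The left side is $6\cdot10^7k^4$, and the right side is below $3\cdot10^7k^4$. This contradiction proves part 2. ∎

## 6. What remains open

The worst-case cost of making an $s$-bit linear sketch robust lies between $\tilde\Omega(s^{3/2})$ and $\tilde O(s^3)$. We do not determine the exact exponent. The algorithm of Theorem 1 takes time exponential in $s$, and the dependence on $\varepsilon$ in Theorem 2 is not optimized.

## References

- [BBCKY] J. Błasiok, V. Braverman, S. Chestnut, R. Krauthgamer, L. Yang. Streaming symmetric norms via measure concentration. STOC 2017.
- [BEO] O. Ben-Eliezer, T. Eden, K. Onak. Adversarially robust streaming via dense–sparse trade-offs. arXiv:2109.03785.
- [BGL+] M. Braverman, S. Garg, Q. Li, S. Wang, D. Woodruff, J. Zhang. A new information complexity measure for multi-pass streaming with applications. STOC 2024.
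- [BJWY] O. Ben-Eliezer, R. Jayaram, D. Woodruff, E. Yogev. A framework for adversarially robust streaming algorithms. arXiv:2003.14265.
- [BMWZ] V. Braverman, J. Manning, Z. S. Wu, S. Zhou. Private data stream analysis for universal symmetric norm estimation. arXiv, July 2023.
- [CGS] A. Chakrabarti, P. Ghosh, M. Stoeckl. Adversarially robust coloring for graph streams. ITCS 2022.
- [CM] G. Cormode, S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. J. Algorithms, 2005.
- [DFH+] C. Dwork, V. Feldman, M. Hardt, T. Pitassi, O. Reingold, A. Roth. Generalization in adaptive data analysis and holdout reuse. NIPS 2015.
- [G24] E. Gribelyuk, H. Lin, D. Woodruff, H. Yu, S. Zhou. A strong separation for adversarially robust $\ell_0$ estimation for linear sketches. arXiv:2409.16153.
- [G26a] Same authors. Adversarial robustness on insertion-deletion streams. arXiv:2602.20854.
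- [G26b] Same authors. Adversarial robustness for small frequency moments and a weak equivalence theorem for turnstile streams. arXiv:2607.06312.
- [G26c] E. Gribelyuk, H. Lin, X. Lyu, M. Majid, D. Woodruff, H. Yu, S. Zhou. Adaptive data analysis and adversarial robustness on insertion-deletion streams. arXiv:2611.08699.
- [HKMMS] A. Hassidim, H. Kaplan, Y. Mansour, Y. Matias, U. Stemmer. Adversarially robust streaming algorithms via differential privacy. NeurIPS 2020.
- [HR] M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.
- [HW] M. Hardt, D. Woodruff. How robust are linear sketches to adaptive inputs? STOC 2013.
- [IW] P. Indyk, D. Woodruff. Optimal approximations of the frequency moments of data streams. STOC 2005.
- [Jay] T. S. Jayram. Hellinger strikes back: a note on the multi-party information complexity of AND. RANDOM 2009.
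- [KMNS] H. Kaplan, Y. Mansour, K. Nissim, U. Stemmer. Separating adaptive streaming from oblivious streaming. arXiv:2101.10836.
- [LZ] S. Lovett, J. Zhang. Streaming lower bounds and asymmetric set-disjointness. FOCS 2023.
- [RRST] R. Rogers, A. Roth, A. Smith, O. Thakkar. Max-information, differential privacy, and post-selection hypothesis testing. FOCS 2016.
- [SU] T. Steinke, J. Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. COLT 2015.
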